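\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bR}{\mathbf R}
\newcommand{\bA}{\mathbf A}
\newcommand{\half}{\tfrac12}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{On the sufficiency of component correlations,\\ the rank likelihood and associated efficient estimators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ranks are the natural data for studying an association when the marginal distributions are unknown, but outside special models, such as Gaussian copulas, it has not been known whether they retain all the information about it. In this paper we show that asymptotically they do, for every joint distribution with continuous marginals, in any dimension and without smoothness assumptions. We derive an orthogonal decomposition of an arbitrary score into a score generated by monotone transformations of the variables and a limit of influence functions of component correlations, the terms in Bergsma's expansion of his coefficient $\rho^*$. It follows that the rank likelihood is locally asymptotically normal with exactly the semiparametric efficient information. For every regular parametric copula family we construct from the component correlations an explicit rank estimator which attains the information bound, and we prove a Bernstein--von Mises theorem for the rank likelihood. Covariates are allowed, so that transformation models are obtained as a special case.

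\medskip\noindent
{\em AMS subject classifications.} Primary 62H20, 62G20; secondary 62H05, 62B15.

\noindent
{\em Key words.} Component correlation, copula, rank likelihood, semiparametric efficiency, tangent space, local asymptotic normality, transformation model.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec1}

We show that, when the marginal distributions are unknown, the ranks of a sample hold asymptotically all the available information about an association, and that this information can be extracted from a slowly growing number of ordinary correlations. These are the components of the coefficient $\rho^*$ of Bergsma (2006), which we now recall. Let two continuously distributed random variables have grades $U$ and $V$, and put
\[
 q_0(u)=1,\qquad q_k(u)=\sqrt2\cos(k\pi u)\quad(k\ge1).
\]
The component correlations are $\rho_{kl}=Eq_k(U)q_l(V)$ for $k,l\ge1$, and
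\[
 \rho^*(U,V)=\frac{90}{\pi^4}\sum_{k,l=1}^\infty\frac{\rho_{kl}^2}{k^2l^2}.
\]
This is the square of what is now called the distance correlation (Sz\'ekely, Rizzo and Bakirov, 2007). Sample versions $\hat\rho_{kl}$ are obtained by replacing each grade by $(\text{rank}-\half)/n$. Bergsma proposed to investigate an association by examining the $\hat\rho_{kl}$. He pointed out that the $\rho_{kl}$ parameterize the copula, and that it is debated whether too much is given up in passing to grades.

Now suppose the copula belongs to a parametric family with parameter $\theta$ and score $\ell$. Part of the effect of a small change in $\theta$ can be imitated by changing the marginals. What remains of $\ell$ is the efficient score $\tilde\ell$, and its covariance matrix $\tilde I$ is the efficient information. No regular estimator, whether based on ranks or not, has asymptotic covariance smaller than $\tilde I^{-1}$. Since the ranks are the maximal invariant under changes of the marginals, one may hope that they attain this bound. This has been proved for Gaussian copulas. To our knowledge the general question has remained open, even for smooth bivariate families.

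In this paper we answer it affirmatively. The central result is that, at every distribution with continuous marginals,
\begin{equation}\label{decomp}
 \{\text{all scores}\}=
 \left\{\begin{array}{c}\text{scores of changes}\\ \text{in the marginals}\end{array}\right\}
 \oplus
 \left\{\begin{array}{c}\text{closed span of the influence}\\ \text{functions of the components}\end{array}\right\}.
\end{equation}
That the two parts are orthogonal is elementary. The substance of (\ref{decomp}) is that nothing is left over. From it we obtain, for observations $W_1,\ldots,W_n$,
\[
 \log\frac{\Pr_{\theta+b/\sqrt n}(\text{observed ranks})}{\Pr_\theta(\text{observed ranks})}
 =\frac1{\sqrt n}\sum_{i=1}^nb'\tilde\ell(W_i)-\half b'\tilde Ib+o_P(1).
\]
A further main result is an explicit estimator, computed from the component correlations, with asymptotic covariance $\tilde I^{-1}$. For copula families it needs only the conditions of parametric theory: differentiability in quadratic mean, nonsingular Fisher information and identifiability. The copula need not be smooth in its arguments, and need not have a density.

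The decomposition has the following statistical interpretation. If a small change in a joint distribution is not noticed, to first order, by any component correlation, then to first order it is a relabelling of the axes. Hence there is no aspect of an association which the raw data could reveal at the rate $n^{-1/2}$ and the components would miss.

The rest of the paper has four sections. In Section~\ref{sec2} we study the influence functions of the components. A score orthogonal to all of them satisfies a transport equation along a vector field which acts on each variable separately. The field need not be Lipschitz, and we show how to obtain monotone transformations from it nevertheless.

These results are used in Section~\ref{sec3} to prove (\ref{decomp}) and the expansion of the rank likelihood. We also show that every test is matched by a rank test when the marginals are least favourable.

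Section~\ref{sec4} concerns estimation. We give the information bound and two rank estimators which attain it, one based on the components and one on the posterior distribution given the ranks.

In Section~\ref{sec5} we verify that for smooth copulas our bound is the one found in the literature, and we consider some examples.

The closest earlier work is as follows. The information bound for copula models is described by Bickel, Klaassen, Ritov and Wellner (1993, Section 4.7). The standard rank estimator, that of Genest, Ghoudi and Rivest (1995), does not in general attain it (Genest and Werker, 2002). The sieve estimator of Chen, Fan and Tsyrennikov (2006) attains it under smoothness conditions, but is not a function of the ranks. Hoff (2007) proposed inference on copulas from the rank likelihood. For Gaussian copulas, Klaassen and Wellner (1997) and Segers, van den Akker and Werker (2014) gave efficient rank estimators, and Hoff, Niu and Wellner (2014) obtained the expansion displayed above. For one ranked variable with covariates, Bickel and Ritov (1997) obtained such an expansion under smoothness conditions. Le Cam and Yang (1988) and Hallin and Werker (2003) give general frameworks for reducing an experiment to a statistic or an invariant; what has been missing for copulas is the identification of the information that survives. Recent work on rank measures of dependence, such as Gr\"unewald and Huang (2026), Bergsma and Dassios (2026) and Baringhaus and Gr\"ubel (2026), is concerned with characterizing and testing independence. Our aim, on the other hand, is to treat an arbitrary association.

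We use the following conventions. The observations $W_i=(X_i,Z_i)$ are iid. The vector $X_i$, of dimension $d\ge1$, is to be ranked coordinatewise, and by identifying $\bR$ with $(0,1)$ we take it to lie in $(0,1)^d$. The variable $Z_i$ lies in a space $\cZ$ with a countably generated $\sigma$-field and is kept as it is. It may be absent. The rank of $X_{ij}$ among $X_{1j},\ldots,X_{nj}$ is $R_{ij}$, and $\cR_n$ is the $\sigma$-field generated by the $R_{ij}$ and the $Z_i$. A rank procedure is one which is $\cR_n$-measurable.

Let $\Psi$ be the group of maps $\psi(x,z)=(\psi_1(x_1),\ldots,\psi_d(x_d),z)$, where the $\psi_j$ are increasing homeomorphisms of $(0,1)$. We write $\psi Q$ for the image of a law $Q$. A law is {\em proper} if its $d$ marginal distribution functions are continuous and strictly increasing. They then form an element $F^Q$ of $\Psi$, and $F^QQ$ is the {\em grade law} of $Q$. Continuous variables have the same ranks as their grades, so statements about rank procedures do not depend on the strict monotonicity.

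The letter $P$ always denotes a law whose $d$ marginals are uniform, and under $P$ we write $U$ for $X$. Nothing else is assumed about $P$. Expectations $E$, norms and inner products refer to $P$, we write $Qf=\int f\,dQ$, and $L_0^2$ is the set of $h\in L^2(P)$ with $Ph=0$. We put $\Delta_n(h)=n^{-1/2}\sum_ih(W_i)$. The Hellinger distance $H$ is given by $H(Q,Q')^2=\int(\sqrt{dQ}-\sqrt{dQ'})^2$, so the total variation distance lies between $H^2/2$ and $H$. A path $Q_t$, $t\downarrow0$, has {\em score} $h\in L_0^2$ if
\[
 \int\Bigl(\sqrt{dQ_t}-\sqrt{dP}-\half th\sqrt{dP}\Bigr)^2=o(t^2).
\]
If $Q_t=r_t^2P+Q_t^\perp$ is the Lebesgue decomposition, with $r_t\ge0$, this says that $(r_t-1)/t\to h/2$ in $L^2(P)$ and that $Q_t^\perp$ has mass $o(t^2)$. For a sequence $Q_n$ we take $t=n^{-1/2}$. Finally, $C$ and $c$ are positive constants whose values may change.

\section{Properties of the component correlations}\label{sec2}

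In Section~\ref{key} we define the components in general and give their expansions. In Section~\ref{orth} we derive the equation satisfied by a score which is orthogonal to all their influence functions. The differential equation to which it leads is solved in Section~\ref{flow}.

\subsection{Key properties of the components}\label{key}

Fix a countable algebra of sets generating the $\sigma$-field of $\cZ$. Let $g_1,g_2,\ldots$ be the functions
\[
 q_{k_1}(u_1)\cdots q_{k_d}(u_d)\,e(z),\qquad k_1,\ldots,k_d\ge0,
\]
with $e$ the indicator of a set in this algebra. We order them so that the frequencies occurring in $g_k$ are at most $k$. Their span is dense in $L^2(P)$. For $g$ in this span and proper $Q$ define
\[
 \rho(g,Q)=Q(g\circ F^Q),\qquad
 \hat\rho(g)=\frac1n\sum_{i=1}^ng(\hat U_i,Z_i),\qquad \hat U_{ij}=\frac{R_{ij}-\half}n .
\]
We call $\rho(g_k,Q)$ and $\hat\rho(g_k)$ the population and sample {\em components}. For $d=2$, $k_1,k_2\ge1$ and no $Z$ they are the component correlations of Section~\ref{sec1}. With $F=F^Q$ and $\partial_j=\partial/\partial u_j$, let
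\[
 A_Qg(w)=g(F(w))-\rho(g,Q)+\sum_{j=1}^d\int\bigl[1\{x_j\le x_j'\}-F_j(x_j')\bigr](\partial_jg)(F(w'))\,dQ(w'),
\]
where $w=(x,z)$ and $w'=(x',z')$. We write $A$ for $A_P$. The next lemma shows that $Ag$ is the influence function of $\hat\rho(g)$.

\begin{lemma}\label{lem1}
Let $B$ be a bound for $g$ and its first and second derivatives in $u$. Then, with constants depending only on $d$:
\begin{enumerate}
\item $\hat\rho(g)-Pg=n^{-1/2}\Delta_n(Ag)+\xi_n$, where $(E\xi_n^2)^{1/2}\le CB/n$.
\item $P^n(|\hat\rho(g)-Pg|>Bx)\le Ce^{-cnx^2}$ for all $x>0$.
\item If $Q=r^2P+Q^\perp$ is proper and $H=H(Q,P)$, then
\[
 |\rho(g,Q)-Pg-2\ip{r-1}{Ag}|\le CBH^2,\qquad \sup|A_Qg-Ag|\le CBH .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\delta_n=\max_{i,j}|\hat U_{ij}-U_{ij}|$. The Dvoretzky--Kiefer--Wolfowitz inequality (Massart, 1990) gives $P^n(\delta_n>x)\le2de^{-2nx^2}$.

Part 1: Let $\gamma(a,b)=1\{a<b\}+\half1\{a=b\}$, so that $\hat U_{ij}=n^{-1}\sum_k\gamma(U_{kj},U_{ij})$. By Taylor's formula,
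\[
 \hat\rho(g)=\frac1n\sum_ig(W_i)+\frac1{n^2}\sum_{i,k}v(W_i,W_k)+O(B\delta_n^2),
\]
where $v(w,w')=\sum_j\partial_jg(w)[\gamma(u_j',u_j)-u_j]$. The kernel $v$ has mean zero in its second argument, and $\bar v(w')=\int v(w,w')\,dP(w)$ is the last term of $Ag(w')$. Hence $v(w,w')-\bar v(w')$ has mean zero in each argument. It is bounded by $CB$, so its average over all pairs has second moment at most $CB^2/n^2$. Since $E\delta_n^4\le C/n^2$, the result follows.

Part 2: We have $|\hat\rho(g)-n^{-1}\sum_ig(W_i)|\le dB\delta_n$. Now apply Hoeffding's inequality to the average.

Part 3: The total variation distance between $Q$ and $P$ is at most $H$, so $\sup_u|F_j(u)-u|\le H$. This gives the second inequality term by term. It also gives
\[
 \rho(g,Q)=Qg+\sum_jP\bigl[(F_j(U_j)-U_j)\,\partial_jg\bigr]+O(BH^2)=Pg+Q(Ag)+O(BH^2).
\]
Finally, since $P(Ag)=0$,
\[
 Q(Ag)=2\ip{r-1}{Ag}+P[(r-1)^2Ag]+Q^\perp(Ag),
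\]
and the last two terms are $O(BH^2)$.
\end{proof}

\noindent Note that for $g_k$ we can take $B=Ck^2$. Linearizations such as Part 1 are classical; see Ruymgaart, Shorack and van Zwet (1972). Because $g$ is smooth, no smoothness of $P$ is needed.

\subsection{Scores orthogonal to all components}\label{orth}

Let $\cE$ be the closed span of $Ag_1,Ag_2,\ldots$ in $L_0^2$, and let $\cN$ be its orthogonal complement in $L_0^2$. To $h\in L_0^2$ we attach the functions
\[
 a_j(u)=P(h\,1\{U_j\le u\})=\int_0^uE(h\mid U_j=v)\,dv .
\]
They belong to the space $H_0^1$ of absolutely continuous functions on $[0,1]$ which vanish at $0$ and $1$ and have a square integrable derivative. By Fubini's theorem,
\begin{equation}\label{adj}
 \ip h{Ag}=P(hg)+\sum_jP[a_j(U_j)\,\partial_jg].
\end{equation}
Thus $h\in\cN$ iff
\begin{equation}\label{weak}
 P(hg)=P(Dg),\qquad Dg=-\sum_ja_j(u_j)\,\partial_jg,
\end{equation}
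for $g=g_1,g_2,\ldots$. Formally, (\ref{weak}) says that $h$ is the score obtained by moving each $U_j$ with velocity $-a_j(U_j)$. To justify this we need (\ref{weak}) for functions which may be discontinuous at the zeroes of the $a_j$.

Let $O_j=\{u:a_j(u)\ne0\}$, an open subset of $(0,1)$. Let $\cA_j$ be the class of bounded Borel functions $f$ on $(0,1)$ which are locally absolutely continuous on $O_j$ and for which
\[
 D_jf=-a_jf'\ \text{ on }O_j,\qquad D_jf=0\ \text{ elsewhere},
\]
is integrable. This class is an algebra, and $D_j$ satisfies the product rule on it.

\begin{lemma}\label{lem2}
Let $h\in\cN$. Then $P(hg)=P(Dg)$ for every function
\[
 g(u,z)=G\bigl(f_1(u_1),\ldots,f_d(u_d),e(z)\bigr),
\]
where $f_j\in\cA_j$, $e$ is a bounded measurable vector function and $G$ is continuously differentiable. Here $Dg=\sum_{j=1}^d(\partial_jG)(f_1,\ldots,f_d,e)\,D_jf_j$.
\end{lemma}

\begin{proof}
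We first consider products $g=f_1(u_1)\cdots f_d(u_d)e(z)$. The identity holds when the $f_j$ are cosine polynomials and $e$ is a linear combination of indicators from the fixed algebra. By bounded convergence it holds for every bounded measurable $e$.

We now enlarge the class of the factors $f_j$, one at a time, keeping the others fixed. Since $U_j$ is uniform, the identity is preserved under any limit in which $f_j$ converges boundedly almost everywhere and $D_jf_j$ converges in $L^1(0,1)$ to $D_j$ of the limit. We drop the index $j$ and take three such limits.

First let $f$ be absolutely continuous on $[0,1]$. Choose sine polynomials $s_\nu\to f'$ in $L^1$. Then $f(0)+\int_0^us_\nu$ is a cosine polynomial and converges to $f$ in the required sense.

Next let $f\in\cA$, and put $\chi_\varepsilon=\min\{1,(|a|/\varepsilon-1)_+\}$. The function $f\chi_\varepsilon$ is absolutely continuous on $[0,1]$, because it vanishes outside the compact subset $\{|a|\ge\varepsilon\}$ of $O$. As $\varepsilon\downarrow0$ it tends boundedly to $f1_O$. Furthermore $D(f\chi_\varepsilon)=\chi_\varepsilon Df+fD\chi_\varepsilon$, and
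\[
 |D\chi_\varepsilon|\le2|a'|\,1\{0<|a|\le2\varepsilon\}\to0\quad\text{in }L^1 .
\]
Hence the identity holds for $f1_O$.

Finally, by subtraction it holds for $f_01_{O^c}$ when $f_0$ is smooth, and $D(f_01_{O^c})=0$. Letting $f_0$ tend boundedly almost everywhere to $f$, we obtain it for $f1_{O^c}$, and so for $f$.

The lemma is now proved for polynomials $G$. The general case follows by approximating $G$ and its gradient uniformly on a cube by a polynomial and its gradient.
\end{proof}

\noindent Cutting off near a set on which the field degenerates is a familiar device in the theory of transport equations of DiPerna and Lions (1989). It works here for an arbitrary $P$ because each $a_j$ depends on one variable only, and that variable is uniform.

\subsection{Solving the equation $du/dt=-a(u)$}\label{flow}

A function $a\in H_0^1$ need not be Lipschitz, so solutions of $du/dt=-a(u)$ may reach a zero of $a$ in finite time. The solution maps are then neither continuous nor one-to-one. The next lemma shows that they can be repaired on a set of measure $o(t^2)$, which is just small enough not to affect a score. We define $O$, $\cA$ and $D$ from $a$ as above.

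\begin{lemma}\label{lem3}
Let $a\in H_0^1$. There are maps $\phi_t:(0,1)\to[0,1]$, $t\ge0$, and increasing homeomorphisms $\psi_t$ of $(0,1)$, $t>0$, such that:
\begin{enumerate}
\item $\phi_0(u)=u$, $t\mapsto\phi_t(u)$ is continuously differentiable, $\phi_t\in\cA$, and
$\partial_t\phi_t=D\phi_t=-a\circ\phi_t$.
\item $|\psi_t(u)-u|\le t\sup|a|$, and the set $\{\psi_t\ne\phi_t\}$ has Lebesgue measure $o(t^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Outside $O$ put $\phi_t(u)=\psi_t(u)=u$. Let $O_0$ be a component interval of $O$, and let $\sigma$ be a primitive of $-1/a$ on $O_0$. It maps $O_0$ diffeomorphically onto an interval $(\alpha,\beta)$, with $-\infty\le\alpha<\beta\le\infty$.

Part 1: Let $\tau=\sigma^{-1}$. If $\beta$ is finite, extend $\tau$ to $[\beta,\infty)$ by its limit at $\beta$. This limit is an endpoint of $O_0$, and hence a zero of $a$. Therefore $\tau$ is continuously differentiable on $(\alpha,\infty)$, with $\tau'=-a\circ\tau$. Put $\phi_t(u)=\tau(\sigma(u)+t)$ on $O_0$. Then $\partial_t\phi_t=-a\circ\phi_t$ and $\phi_t'=(a\circ\phi_t)/a$, as required.

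Part 2: Consider the two subintervals $\{\sigma\le\alpha+2t\}$ and $\{\sigma\ge\beta-2t\}$ of $O_0$, which are empty if $\alpha$ or $\beta$, respectively, is infinite. If $\beta-\alpha\le4t$ they cover $O_0$, and we let $\psi_t$ be the identity on $O_0$. Otherwise we put $\psi_t=\phi_t$ between them. There $\sigma\circ\phi_t=\sigma+t$, with values in $(\alpha+3t,\beta-t)$. On the two subintervals we extend $\psi_t$ continuously and linearly so that the endpoints of $O_0$ are fixed. In each case $\psi_t$ is an increasing bijection of $O_0$. So it is an increasing homeomorphism of $(0,1)$. Since $|\phi_t(u)-u|\le t\sup|a|$, the same bound holds for $\psi_t$.

Let $J$ be one of the subintervals and $|J|$ its length. We have $\int_Jdu/|a|\le2t$, and $a$ vanishes at one end of $J$. By the Cauchy--Schwarz inequality,
\[
 |J|\le2t\sup_J|a|\le2t\,|J|^{1/2}\Bigl(\int_Ja'^2\Bigr)^{1/2},
 \qquad\text{so}\qquad |J|\le4t^2\int_Ja'^2 .
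\]
Let $E_t$ be the union of the subintervals over all components of $O$. It contains $\{\psi_t\ne\phi_t\}$, and each point lies in at most two subintervals. Hence
\[
 |E_t|\le8t^2\int_{E_t}a'^2 .
\]
This shows first that $|E_t|\to0$, and then, since $a'^2$ is integrable, that $|E_t|=o(t^2)$.
\end{proof}

\noindent Note that $\psi_t$ and its inverse preserve Lebesgue null sets. The transformed marginals therefore have positive densities.

\section{Properties of the ranks}\label{sec3}

We now use Section~\ref{sec2} to determine the information in $\cR_n$. The decomposition (\ref{decomp}) is proved in Section~\ref{dec}, the rank likelihood is treated in Section~\ref{lik}, and tests in Section~\ref{tests}.

\subsection{Orthogonal decomposition of the scores}\label{dec}

By definition $L_0^2=\cN\oplus\cE$. The following theorem identifies $\cN$.

\begin{theorem}\label{th1}
Let $P$ be any law with uniform marginals, and let $h\in L_0^2$. Then:
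\begin{enumerate}
\item $h$ is the score of a path $\psi_tP$, with $\psi_t\in\Psi$, iff $h\in\cN$.
\item If $h\in\cN$, the $\psi_t$ can be chosen so that, for every path $Q_t$ with a score $h_0$, the path $\psi_tQ_t$ has score $h_0+h$.
\end{enumerate}
\end{theorem}

\noindent In particular, the scores generated by the marginals form a closed linear space. We write $\tilde h$ for the projection of $h$ on $\cE$. By the theorem, $\tilde h$ is what remains of $h$ after everything that can be imitated by the marginals has been removed.

\begin{proof}[Proof of Theorem~\ref{th1}]
Part 1: Suppose $\psi_tP$ has score $h$. Since $\rho(g_k,\psi_tP)=Pg_k$, Part 3 of Lemma~\ref{lem1} gives $\ip h{Ag_k}=0$ for all $k$, so $h\in\cN$.

Conversely, let $h\in\cN$. Apply Lemma~\ref{lem3} to each $a_j$, and let $\phi_t$ and $\psi_t$ now denote the resulting maps acting on all $d$ coordinates and fixing $z$. Since the marginals of $P$ are uniform, $P(\psi_t\ne\phi_t)=o(t^2)$, so $H(\psi_tP,\phi_tP)=o(t)$. It is therefore enough to show that $P_t=\phi_tP$, a law on $[0,1]^d\times\cZ$, has score $h$.

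Let $\cS$ be the class of functions $G(u,e(z))$ with $G$ continuously differentiable and $e$ a bounded measurable vector function. It is dense in $L^2$ of any finite measure on $[0,1]^d\times\cZ$. For $g\in\cS$, Lemma~\ref{lem3} and the chain rule give $\partial_t(g\circ\phi_t)=D(g\circ\phi_t)$, and this function is bounded. By Lemma~\ref{lem2},
\begin{equation}\label{deriv}
 P[\partial_t(g\circ\phi_t)]=P[h\,(g\circ\phi_t)].
\end{equation}

We next bound the Hellinger distance. Let $g\in\cS$ satisfy $\inf g>-1$ on $[0,1]^d\times\cZ$. For $0\le s\le1$ put $g^{(s)}=g/(1+sg)$. Then $g^{(s)}\in\cS$ and $\partial_sg^{(s)}=-(g^{(s)})^2$. Writing $y_s=g^{(s)}\circ\phi_{st}$ and using (\ref{deriv}), we obtain
\[
 \frac d{ds}Py_s=P(thy_s-y_s^2)\le\tfrac14t^2\|h\|^2 .
\]
Integration over $s$ yields
\begin{equation}\label{dual}
 P_t\Bigl(\frac g{1+g}\Bigr)-Pg\le\tfrac14t^2\|h\|^2 .
\end{equation}
By density in $L^2(P+P_t)$ and smooth truncation, (\ref{dual}) extends to all bounded measurable $g$ with $\inf g>-1$. Let $p$ and $p_t$ be the densities of $P$ and $P_t$ with respect to $P+P_t$, and take for $1+g$ the function $\sqrt{p_t/p}$ truncated to $[1/M,M]$. As $M\to\infty$, the integrand $p_tg/(1+g)-pg$ is nonnegative and increases to $(\sqrt{p_t}-\sqrt p)^2$. Hence $H(P_t,P)\le t\|h\|/2$.

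Write $P_t=r_t^2P+P_t^\perp$ and $\eta_t=(r_t-1)/t$. The bound just obtained reads
\begin{equation}\label{norm}
 \|\eta_t\|^2+t^{-2}P_t^\perp(1)\le\tfrac14\|h\|^2 .
\end{equation}
For $g\in\cS$ it follows that
\[
 t^{-1}(P_tg-Pg)=2\ip{\eta_t}g+tP(\eta_t^2g)+t^{-1}P_t^\perp g=2\ip{\eta_t}g+O(t).
\]
By (\ref{deriv}) the left hand side tends to $\ip hg$. Thus $\eta_t\to h/2$ weakly in $L^2(P)$. Together with (\ref{norm}) this forces $\eta_t\to h/2$ in norm and $P_t^\perp(1)=o(t^2)$. So $P_t$ has score $h$.

Part 2: Take the same $\psi_t$. Let $h_1\in\cS\cap L_0^2$ and $Q_t^1=(1+th_1)P$. Then
\[
 \psi_tQ_t^1=(1+th_1\circ\psi_t^{-1})\,\psi_tP,
\]
and $h_1\circ\psi_t^{-1}\to h_1$ uniformly by Lemma~\ref{lem3}. Hence $\psi_tQ_t^1$ has score $h_1+h$. Since $\psi_t$ is a measurable bijection with a measurable inverse,
\[
 H(\psi_tQ_t,\psi_tQ_t^1)=H(Q_t,Q_t^1)=\half t\|h_0-h_1\|+o(t).
\]
By the triangle inequality,
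\[
 \limsup_{t\downarrow0}\;t^{-2}\int\Bigl(\sqrt{d(\psi_tQ_t)}-\sqrt{dP}-\half t(h_0+h)\sqrt{dP}\Bigr)^2\le\|h_0-h_1\|^2,
\]
and the right hand side can be made arbitrarily small.
\end{proof}

The choice of $g^{(s)}$ comes from the dual description of the Hellinger distance by a Hamilton--Jacobi inequality, for which see Liero, Mielke and Savar\'e (2018).

\subsection{The rank likelihood}\label{lik}

We use the following result of Le Cam (van der Vaart, 1998, Lemmas 25.14 and 6.4). If $Q_n$ has score $h$, and $L_n$ is the density of the absolutely continuous part of $Q_n^n$ with respect to $P^n$, then
\begin{equation}\label{lan}
 \log L_n=\Delta_n(h)-\half\|h\|^2+o_P(1),
\end{equation}
$EL_n\to1$, and the $L_n$ are uniformly integrable. Let $\Lambda_n$ be the corresponding density for the restrictions of $Q_n^n$ and $P^n$ to $\cR_n$. When there is no $Z$, it is the ratio of the probabilities of the observed ranks. Then we have:

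\begin{theorem}\label{th2}
Let $P$ be any law with uniform marginals, and let the proper laws $Q_n$ have score $h$. Then:
\begin{enumerate}
\item $E[\Delta_n(h)\mid\cR_n]=E[\Delta_n(\tilde h)\mid\cR_n]$, and this differs from $\Delta_n(\tilde h)$ by a term tending to zero in mean square.
\item The $\Lambda_n$ are uniformly integrable, and
\[
 \log\Lambda_n=\Delta_n(\tilde h)-\half\|\tilde h\|^2+o_P(1).
\]
\item There are $\psi_n\in\Psi$ such that $\psi_nQ_n$ has score $\tilde h$, and the total variation distance between $(\psi_nQ_n)^n$ and $\Lambda_nP^n$ tends to zero.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem~\ref{th1} there is a path $\psi_tP$ with score $h-\tilde h$. All the laws $(\psi_tP)^n$ agree with $P^n$ on $\cR_n$.

Part 1: Differentiating the probability of an event in $\cR_n$ along this path, for fixed $n$, gives $E[\Delta_n(h-\tilde h)\mid\cR_n]=0$. For any $g$ in the span of the $g_k$, the statistic $\sqrt n(\hat\rho(g)-Pg)$ is $\cR_n$-measurable. By Lemma~\ref{lem1}, its root mean square distance from $\Delta_n(\tilde h)$ is at most $\|\tilde h-Ag\|+o(1)$. The conditional expectation is at least as close, and $\|\tilde h-Ag\|$ can be made arbitrarily small.

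Part 2: We have $\Lambda_n\ge E(L_n\mid\cR_n)$ and $E\Lambda_n\le1$. Hence $\Lambda_n-E(L_n\mid\cR_n)\to0$ in $L^1$, and the $\Lambda_n$ are uniformly integrable. Let $L_n'$ be the likelihood ratio for the sequence $\psi_{1/\sqrt n}P$. The same argument gives $E(L_n'\mid\cR_n)\to1$ in $L^1$. Put
\[
 M_n=\exp\bigl(E[\Delta_n(\tilde h)\mid\cR_n]-\half\|\tilde h\|^2\bigr).
\]
Since $\|h\|^2=\|\tilde h\|^2+\|h-\tilde h\|^2$, Part 1 and (\ref{lan}) show that $L_n-M_nL_n'\to0$ in probability. On the event $\{M_n\le M\}$, which lies in $\cR_n$, both terms are uniformly integrable. So their difference tends to zero in $L^1$ on this event. Conditioning on $\cR_n$, we obtain
\[
 E\bigl[\,|\Lambda_n-M_n|\,1\{M_n\le M\}\bigr]\to0 .
\]
As $M$ is arbitrary and $\log M_n$ is tight, the expansion follows.

Part 3: Apply Part 2 of Theorem~\ref{th1} to $\tilde h-h\in\cN$ to obtain $\psi_n$. By (\ref{lan}) and Part 2, the likelihood ratio of $(\psi_nQ_n)^n$ differs from $\Lambda_n$ by $o_P(1)$. Both are uniformly integrable, so the difference tends to zero in $L^1$. The mass of the singular part also tends to zero.
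\end{proof}

Note that, by Part 1, the Fisher information in the ranks of $n$ observations is at most $n\|\tilde h\|^2$ for every $n$, and is $n\|\tilde h\|^2+o(n)$. Part 3 says that the ranks are asymptotically sufficient when the marginals are least favourable: the whole sample can then be simulated from the ranks, by drawing from the conditional distribution under $P$.

\subsection{Rank tests}\label{tests}

We immediately have the following.

\begin{corollary}\label{cor1}
Let $T_n$ be any tests with values in $[0,1]$ and $ET_n\le\alpha$. The rank tests $\bar T_n=E(T_n\mid\cR_n)$ have level $\alpha$ at every law with grade law $P$. For every sequence of proper laws $Q_n$ with a score, there are $\psi_n\in\Psi$ such that
\[
 Q_n^n\bar T_n-(\psi_nQ_n)^nT_n\to0 .
\]
\end{corollary}

\begin{proof}
The level is the same at all $\psi P$. Since $E\Lambda_n\to1$ and $\Lambda_n$ is $\cR_n$-measurable, $Q_n^n\bar T_n=E(\Lambda_nT_n)+o(1)$. Now apply Part 3 of Theorem~\ref{th2}.
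\end{proof}

\noindent By the Neyman--Pearson lemma, the limiting power of any level $\alpha$ test against $\psi_nQ_n$ is at most $1-\Phi(z_\alpha-\|\tilde h\|)$. By Le Cam's third lemma, the test which rejects for large $\hat\rho(g)$ has limiting power $1-\Phi(z_\alpha-\ip h{Ag}/\|Ag\|)$. So the bound is approached by finite linear combinations of components.

If $d=2$, there is no $Z$ and $P$ is the independence copula, then $A(q_kq_l)=q_kq_l$ for $k,l\ge1$, and $\cN$ consists of the additive functions. This is the setting of the distribution theory in Bergsma (2006), and there Theorem~\ref{th2} reduces to the classical theory of H\'ajek and \v Sid\'ak (1967).

\section{Efficient estimation}\label{sec4}

In this section $\{P_\theta:\theta\in\Theta\}$ is a family of proper laws, with $\Theta$ open in $\bR^m$. The data have law $\psi P_\theta$, with both $\theta$ and $\psi\in\Psi$ unknown. The information bound is given in Section~\ref{bound}, and estimators attaining it in Sections~\ref{onestep} and~\ref{post}.

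\subsection{The information bound}\label{bound}

Fix the true value $\theta_0$. Applying one element of $\Psi$ to the whole family, and another to the data, we may assume that $P=P_{\theta_0}$ has uniform marginals and is the law of the data. This changes neither the model nor the rank procedures below. Write $\rho_k(\theta)=\rho(g_k,P_\theta)$ and $\hat\rho_k=\hat\rho(g_k)$. We make the following assumptions.
\begin{enumerate}
\item[(R1)] There is a vector $\ell$ of functions in $L_0^2$ such that, as $\delta\to0$,
\[
 \int\Bigl(\sqrt{dP_{\theta_0+\delta}}-\sqrt{dP}-\half\delta'\ell\sqrt{dP}\Bigr)^2=o(|\delta|^2).
\]
\item[(R2)] The matrix $\tilde I=P(\tilde\ell\tilde\ell')$ is nonsingular.
\item[(R3)] If $\rho_k(\theta_\nu)\to\rho_k(\theta_0)$ for every $k$, then $\theta_\nu\to\theta_0$.
\end{enumerate}
Here $\tilde\ell$ is the projection of $\ell$ on $\cE$. By Theorem~\ref{th1} it is the efficient score, and $\tilde I$ is the efficient information.

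For a family of copulas these are the ordinary parametric conditions. Indeed, all marginals are then uniform, so $E(\ell\mid U_j)=0$, and (\ref{adj}) shows that $b'\ell\in\cN$ only if $b'\ell=0$. Thus (R2) holds iff the Fisher information $P(\ell\ell')$ is nonsingular. The cosine products span a dense set of continuous functions, so (R3) says that pointwise convergence of the copulas implies convergence of the parameters.

An estimator $\check\theta_n$, not necessarily based on ranks, is {\em regular} if $\sqrt n(\check\theta_n-\theta_0)-b$ has the same limit distribution along all sequences $\psi_nP_{\theta_0+b/\sqrt n}$ which have a score. By Theorem~\ref{th1}, for each $b$ one of these sequences has score $b'\tilde\ell$. By (\ref{lan}) they form a locally asymptotically normal family with information $\tilde I$. The convolution theorem (van der Vaart and Wellner, 1996, Theorem 3.11.2) then says that the limit distribution of a regular estimator is $N(0,\tilde I^{-1})$ convolved with some other distribution. We call $\check\theta_n$ {\em efficient} if
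\begin{equation}\label{eff}
 \sqrt n(\check\theta_n-\theta_0)=\tilde I^{-1}\Delta_n(\tilde\ell)+o_P(1).
\end{equation}
A rank estimator satisfying (\ref{eff}) is regular with limit $N(0,\tilde I^{-1})$, by Le Cam's third lemma and because its distribution does not depend on $\psi_n$.

The next lemma shows that finitely many components separate $\theta_0$ from the other parameter values.

\begin{lemma}\label{lem4}
Under {\rm(R1)--(R3)} there are $K_0$ and $c_0>0$ such that, for all $\theta\in\Theta$,
\[
 \max_{k\le K_0}|\rho_k(\theta)-\rho_k(\theta_0)|\ge c_0\min\{1,|\theta-\theta_0|\}.
\]
\end{lemma}

\begin{proof}
By Part 3 of Lemma~\ref{lem1}, $\rho_k$ is differentiable at $\theta_0$ with gradient $\ip\ell{Ag_k}$. If $b$ is orthogonal to all these gradients then $b'\ell\in\cN$, so $b=0$ by (R2). Hence finitely many of them span $\bR^m$, which gives the inequality in a neighbourhood of $\theta_0$. If it failed outside this neighbourhood for every $K_0$ and $c_0$, we could find $\theta_\nu$ outside it with $\max_{k\le\nu}|\rho_k(\theta_\nu)-\rho_k(\theta_0)|\le1/\nu$. This contradicts (R3).
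\end{proof}

\subsection{An estimator based on the components}\label{onestep}

Let $K=K_n\to\infty$ with $\log K=o(\log n)$, for example $K=\lceil\log n\rceil$. Let $\hat\rho$ and $\rho(\theta)$ be the vectors of the first $K$ sample and population components. We define the following matrices, none of which depends on the data:
\begin{itemize}
\item $V(\theta)$ is the covariance matrix of $A_{P_\theta}g_1,\ldots,A_{P_\theta}g_K$ under $P_\theta$;
\item $\Omega(\theta)=(V(\theta)+K^{-1}\mathrm{Id})^{-1}$;
\item $J(\theta)$ has columns $\sqrt n\,[\rho(\theta+v_i/\sqrt n)-\rho(\theta)]$, where $v_1,\ldots,v_m$ are the unit vectors of $\bR^m$.
\end{itemize}
As a preliminary estimator $\bar\theta$, take the first point of the grid $\Theta\cap n^{-1/2}\mathbf Z^m$, in a fixed enumeration, at which $\sum_{k\le K}2^{-k}|\hat\rho_k-\rho_k(\theta)|$ is within $1/n$ of its infimum over the grid. With $J$ and $\Omega$ evaluated at $\bar\theta$, put
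\[
 \hat I=J'\Omega J,\qquad \hat\theta=\bar\theta+\hat I^{-1}J'\Omega\,[\hat\rho-\rho(\bar\theta)] .
\]
When these expressions are undefined, $\hat\theta$ may be given any fixed value.

\begin{theorem}\label{th3}
Under {\rm(R1)--(R3)}, the rank estimator $\hat\theta$ is efficient, and $\hat I\to\tilde I$ in probability.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem1}, $E|\hat\rho_k-\rho_k(\theta_0)|\le Ck^2n^{-1/2}$. The same bound holds for $|\rho_k(\theta)-\rho_k(\theta_0)|$ at the grid point nearest to $\theta_0$. So the definition of $\bar\theta$ and the triangle inequality give
\[
 \sum_{k\le K}2^{-k}|\rho_k(\bar\theta)-\rho_k(\theta_0)|=O_P(n^{-1/2}).
\]
By Lemma~\ref{lem4}, $\bar\theta-\theta_0=O_P(n^{-1/2})$. A ball of radius $M/\sqrt n$ contains a bounded number of grid points. It is therefore enough to prove the theorem with $\bar\theta$ replaced by a nonrandom sequence $\theta_n=\theta_0+b_n/\sqrt n$, with $b_n$ bounded.

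Define $\bA:\bR^K\to L^2(P)$ by $\bA v=\sum_kv_kAg_k$. Then $\bA^*f=(\ip f{Ag_k})_{k\le K}$ and $V(\theta_0)=\bA^*\bA$. Put
\[
 \Pi_n=\bA\,\Omega(\theta_0)\,\bA^* .
\]
We first show that $\Pi_n$ converges strongly to the projection on $\cE$. We have $0\le\Pi_n\le\mathrm{Id}$, and $\Pi_nf=0$ if $f$ is orthogonal to $\cE$. If $f\in\cE$, then
\[
 \|f-\Pi_nf\|^2\le\ip f{f-\Pi_nf}=\min_{v\in\bR^K}\bigl(\|f-\bA v\|^2+K^{-1}|v|^2\bigr)\to0 .
\]

Let $\varepsilon_n$ stand for any vector or matrix whose norm is $O_P(K^Cn^{-1/2})$ for some $C$. Such a term tends to zero, and remains of this form when multiplied by a factor which is $O_P(K^C)$. By (R1), the root density $r$ of $P_{\theta_0+b/\sqrt n}$ satisfies $\|2\sqrt n(r-1)-b'\ell\|\to0$ uniformly for bounded $b$. So Part 3 of Lemma~\ref{lem1} gives
\[
 \sqrt n\,[\rho(\theta_n)-\rho(\theta_0)]=\bA^*f_n+\varepsilon_n,\qquad J(\theta_n)=\bA^*\ell_n+\varepsilon_n,
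\]
where $f_n$ and the vector $\ell_n$ are nonrandom, $\|f_n-b_n'\ell\|\to0$ and $\ell_n\to\ell$ in $L^2(P)$. It also gives $V(\theta_n)=V(\theta_0)+\varepsilon_n$. Since $\Omega$ has norm at most $K$, it follows that $\Omega(\theta_n)=\Omega(\theta_0)+\varepsilon_n$. By Part 1 of the same lemma,
\[
 \sqrt n\,[\hat\rho-\rho(\theta_0)]=(\Delta_n(Ag_k))_{k\le K}+\varepsilon_n .
\]
Multiplying these expansions, we obtain $J'\Omega J=P[\ell_n(\Pi_n\ell_n)']+\varepsilon_n\to\tilde I$, and
\begin{align*}
 \sqrt n\,J'\Omega\,[\hat\rho-\rho(\theta_n)]
 &=\Delta_n(\Pi_n\ell_n)-P(f_n\,\Pi_n\ell_n)+\varepsilon_n\\
 &=\Delta_n(\tilde\ell)-\tilde Ib_n+o_P(1).
\end{align*}
In the last step we used that the functions $\Pi_n\ell_n$ are nonrandom, have mean zero and tend to $\tilde\ell$ in $L^2(P)$. Substitution into the definition of $\hat\theta$ yields (\ref{eff}).
\end{proof}

Note that $\hat\theta$ does not depend on $\theta_0$. It is thus efficient at every parameter value at which (R1)--(R3) hold, and $n(\hat\theta-\theta)'\hat I(\hat\theta-\theta)$ gives asymptotically correct chi-square confidence regions. Neither the marginal densities nor the derivatives of the copula are estimated. The grid and the finite differences are due to Le Cam (see van der Vaart, 1998, Section 5.7), and regularized weighting of many moments was studied by Carrasco and Florens (2000). It is Theorem~\ref{th1} which shows that these particular moments suffice.

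\subsection{The posterior distribution given the ranks}\label{post}

Suppose the restrictions of the $P_\theta^n$ to $\cR_n$ have densities $p_n(\theta)$ with respect to a $\sigma$-finite measure, jointly measurable in $\theta$ and the data. When there is no $Z$, $p_n(\theta)$ is simply the probability of the observed ranks. For a prior probability density $\pi$, the {\em rank posterior} has density proportional to $\pi(\theta)p_n(\theta)$. It requires no prior for the marginals and no tuning constants.

\begin{theorem}\label{th4}
Assume {\rm(R1)--(R3)}, and let $\pi$ be continuous and positive at $\theta_0$. Then the total variation distance between the rank posterior distribution of $\sqrt n(\theta-\theta_0)$ and
\[
 N\bigl(\tilde I^{-1}\Delta_n(\tilde\ell),\,\tilde I^{-1}\bigr)
\]
tends to zero in probability. In particular, the coordinatewise posterior median is efficient.
\end{theorem}

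\begin{proof}
Put $\pi_n(b)=\pi(\theta_0+b/\sqrt n)$, with $\pi=0$ outside $\Theta$, and
\[
 \Lambda_n(b)=\frac{p_n(\theta_0+b/\sqrt n)}{p_n(\theta_0)},\qquad
 \Gamma_n(b)=\exp\bigl(b'\Delta_n(\tilde\ell)-\half b'\tilde Ib\bigr).
\]
The integral of $\Gamma_n$ is bounded away from zero. So it suffices to prove that
\begin{equation}\label{bvm}
 \int|\pi_n(b)\Lambda_n(b)-\pi(\theta_0)\Gamma_n(b)|\,db\to0\quad\text{in probability.}
\end{equation}

First consider $|b|\le M$. On the event $\{|\Delta_n(\tilde\ell)|\le M'\}$, Theorem~\ref{th2} shows that $\Lambda_n(b)-\Gamma_n(b)\to0$ in $L^1$ for each $b$, and the $L^1$ norm is at most $1+e^{MM'}$. By Fubini's theorem, dominated convergence and tightness of $\Delta_n(\tilde\ell)$, this part of (\ref{bvm}) tends to zero in probability.

Next consider $|b|>M$, with $n\ge M^2$. Let $B_n\in\cR_n$ be the event that
\[
 \max_{k\le K_0}|\hat\rho_k-\rho_k(\theta_0)|\le\half c_0M/\sqrt n .
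\]
By Part 2 of Lemma~\ref{lem1}, $P^n(B_n^c)\le Ce^{-cM^2}$. If $\theta=\theta_0+b/\sqrt n$ then, by Lemma~\ref{lem4}, on $B_n$ some $\hat\rho_k$ with $k\le K_0$ differs from $\rho_k(\theta)$ by at least $\half c_0\min\{1,|b|/\sqrt n\}$. Applying Part 2 of Lemma~\ref{lem1} to the grade law of $P_\theta$, we get
\[
 E[1_{B_n}\Lambda_n(b)]\le P_\theta^n(B_n)\le C\exp(-c\min\{n,|b|^2\}).
\]
Since $\pi$ is bounded near $\theta_0$ and $\int\pi_n=n^{m/2}$, it follows that
\[
 E\Bigl[1_{B_n}\int_{|b|>M}\pi_n\Lambda_n\,db\Bigr]\le C\int_{|b|>M}e^{-c|b|^2}db+Cn^{m/2}e^{-cn}.
\]
By tightness, $\int_{|b|>M}\Gamma_n$ is also small in probability for large $M$. Letting first $n$ and then $M$ tend to infinity proves (\ref{bvm}). The statement on medians follows because the marginals of the normal limit have fixed positive variances.
\end{proof}

The proof follows Le Cam's argument for independent observations (van der Vaart, 1998, Chapter 10), with the components supplying the tests. For continuous data, Theorem~\ref{th4} shows that the procedure proposed by Hoff (2007) is efficient in every copula family satisfying (R1)--(R3).

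\section{Some special models}\label{sec5}

In Section~\ref{smooth} we compute $\cN$ for smooth copulas. Some further models are considered in Section~\ref{further}.

\subsection{Smooth copulas}\label{smooth}

In the literature the information bound is usually derived from smooth changes in the marginals. Suppose there is no $Z$, and that $P$ has a positive, continuously differentiable density $f$ on $(0,1)^d$. Put $s_j=\partial_j\log f$. Changing the $j$th marginal distribution function to $u+ta_j(u)$, for each $j$, formally gives the score
\[
 Sa=\sum_{j=1}^d\bigl[a_j'(u_j)+a_j(u_j)s_j(u)\bigr].
\]
The next lemma shows that our larger class of paths gives the same bound.

\begin{lemma}\label{lem5}
Suppose $E(s_j^2\mid U_j=u)\le C/[u(1-u)]^2$ for all $j$. Then $\cN=\{Sa:a_j\in H_0^1\}$, and the $Sa$ with smooth compactly supported $a_j$ are dense in $\cN$.
\end{lemma}

\begin{proof}
By Hardy's inequality, $\int_0^1a^2/[u(1-u)]^2\,du\le16\int_0^1a'^2$ for $a\in H_0^1$. So $S$ is a bounded map from $(H_0^1)^d$ to $L^2(P)$. For smooth compactly supported $a_j$, integration by parts gives
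\[
 P(g\,Sa)=-\sum_jP[a_j(U_j)\,\partial_jg]
\]
for all smooth $g$ on $[0,1]^d$. Such $a_j$ are dense in $H_0^1$, so the identity holds for all $a_j\in H_0^1$. Taking $g$ to depend on $u_j$ only shows that $E(Sa\mid U_j)=a_j'$. Hence $Sa$ satisfies (\ref{weak}) and lies in $\cN$. Conversely, let $h\in\cN$ and let the $a_j$ be attached to it as in Section~\ref{orth}. Then $h-Sa$ is orthogonal to every $g_k$, so $h=Sa$. The density statement follows from the boundedness of $S$.
\end{proof}

\begin{example}
For the Gaussian copula with nonsingular correlation matrix $\Sigma$, put $x_j=\Phi^{-1}(u_j)$. Then $s_j=[x_j-(\Sigma^{-1}x)_j]/\Phi'(x_j)$, so
\[
 E(s_j^2\mid U_j)=\frac{(\Sigma^{-1})_{jj}-1}{\Phi'(x_j)^2}.
\]
Since $\Phi'(x_j)\ge cu_j(1-u_j)$, Lemma~\ref{lem5} applies, and Theorem~\ref{th2} reduces to the expansion of Hoff, Niu and Wellner (2014). For the bivariate Clayton copula with $\theta>0$ we have $|s_j|\le(3\theta+2)/u_j$, so the lemma applies again.
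\end{example}

\begin{example}
Truncating the expansion of a copula density in the cosine functions gives the family
\[
 f_\theta(u,v)=1+\sum_{k,l=1}^L\theta_{kl}\,q_k(u)q_l(v),
\]
where $\Theta$ is the set on which $f_\theta$ is positive on the closed square. The condition of Lemma~\ref{lem5} and (R1) hold because $f_\theta$ is smooth and bounded away from zero. Conditions (R2) and (R3) hold because $\theta_{kl}$ is itself a component correlation. The natural estimator is $\hat\rho_{kl}$. Theorem~\ref{th3} makes it efficient by a correction involving the higher components, whose population values are known to be zero.
\end{example}

\subsection{Other models}\label{further}

\begin{example}
Let $X=(Y,Y+Y')$, with $Y$ standard normal and $Y'$ independent of $Y$ and equal to $\pm1$ with equal probabilities. The marginals are smooth, but the copula is singular. Translating both coordinates by $t$ gives a path with score $Y$. Translating only one of them by a small $t$ gives a law which is singular with respect to the original one. Thus the coordinates of a path in Theorem~\ref{th1} cannot in general be treated separately. This is why Lemma~\ref{lem3} follows the exact flow of the $a_j$ rather than smoothing them.
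\end{example}

\begin{example}
With $d=1$, let an unknown increasing transformation of $X$ equal $\theta'Z+\epsilon$. Here $E|Z|^2<\infty$, and $\epsilon$ is independent of $Z$ and has a known positive density with finite Fisher information for location. Then (R1) holds, and Theorem~\ref{th2} shows that the ranks and covariates are locally asymptotically normal with the efficient information. This is the problem of Bickel and Ritov (1997), with no further conditions on the density or the covariates. The same conclusion holds for several responses, each with its own unknown transformation, whenever the untransformed model satisfies (R1).
\end{example}

\subsection{Discussion}

For a researcher who wishes to describe an association without modelling the marginals, the results suggest the following approach. The component correlations can be inspected individually, as Bergsma (2006) proposed, in the knowledge that together they miss nothing at the rate $n^{-1/2}$. If a parametric model is then adopted, the same components can be combined as in Section~\ref{onestep} to give efficient estimates and confidence regions. What the ranks do lose is the projection of $\ell$ on $\cN$, and by Theorem~\ref{th1} this part is of use only to someone who has prior knowledge of the marginals.

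Some questions are not settled here. Our results are first order and pointwise in $\theta_0$, and give no guidance on the best $K$ for a given sample size. We have not shown that the maximizer of the rank likelihood is efficient, for which some regularity in $\theta$ beyond (R1) is presumably needed. The ranked variables are assumed continuous: variables with finitely many categories can be placed in $Z$, but the extended rank likelihood for tied data is not covered. Finally, it would be of interest to extend Theorem~\ref{th2} to stationary time series.

\section*{References}
\begingroup\small\parindent=0pt\parskip=3pt

Baringhaus, L. and Gr\"ubel, R. (2026). Efficiency of pattern-based independence test. arXiv:2605.12296.

Bergsma, W. (2006). On a new correlation coefficient, its orthogonal decomposition and associated tests of independence. arXiv:math/0604627.

Bergsma, W. and Dassios, A. (2026). Bergsma--Dassios sign covariance with ties: a nonnegative decomposition and sharp bounds. arXiv:2609.06529.

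Bickel, P. J., Klaassen, C. A. J., Ritov, Y. and Wellner, J. A. (1993). {\em Efficient and Adaptive Estimation for Semiparametric Models}. Johns Hopkins University Press.

Bickel, P. J. and Ritov, Y. (1997). Local asymptotic normality of ranks and covariates in transformation models. In {\em Festschrift for Lucien Le Cam}, 43--54. Springer.

Carrasco, M. and Florens, J.-P. (2000). Generalization of GMM to a continuum of moment conditions. {\em Econometric Theory} 16, 797--834.

Chen, X., Fan, Y. and Tsyrennikov, V. (2006). Efficient estimation of semiparametric multivariate copula models. {\em J. Amer. Statist. Assoc.} 101, 1228--1240.

DiPerna, R. J. and Lions, P.-L. (1989). Ordinary differential equations, transport theory and Sobolev spaces. {\em Invent. Math.} 98, 511--547.

Genest, C., Ghoudi, K. and Rivest, L.-P. (1995). A semiparametric estimation procedure of dependence parameters in multivariate families of distributions. {\em Biometrika} 82, 543--552.

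Genest, C. and Werker, B. J. M. (2002). Conditions for the asymptotic semiparametric efficiency of an omnibus estimator of dependence parameters in copula models. In {\em Distributions with Given Marginals and Statistical Modelling}, 103--112. Kluwer.

Gr\"unewald, S. and Huang, L. (2026). Bergsma--Dassios sign covariance characterises independence for arbitrary real-valued bivariate laws. arXiv:2608.30331.

H\'ajek, J. and \v Sid\'ak, Z. (1967). {\em Theory of Rank Tests}. Academic Press.

Hallin, M. and Werker, B. J. M. (2003). Semi-parametric efficiency, distribution-freeness and invariance. {\em Bernoulli} 9, 137--165.

Hoff, P. D. (2007). Extending the rank likelihood for semiparametric copula estimation. {\em Ann. Appl. Statist.} 1, 265--283.

Hoff, P. D., Niu, X. and Wellner, J. A. (2014). Information bounds for Gaussian copulas. {\em Bernoulli} 20, 604--622.

Klaassen, C. A. J. and Wellner, J. A. (1997). Efficient estimation in the bivariate normal copula model: normal margins are least favourable. {\em Bernoulli} 3, 55--77.

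Le Cam, L. and Yang, G. L. (1988). On the preservation of local asymptotic normality under information loss. {\em Ann. Statist.} 16, 483--520.

Liero, M., Mielke, A. and Savar\'e, G. (2018). Optimal entropy-transport problems and a new Hellinger--Kantorovich distance between positive measures. {\em Invent. Math.} 211, 969--1117.

Massart, P. (1990). The tight constant in the Dvoretzky--Kiefer--Wolfowitz inequality. {\em Ann. Probab.} 18, 1269--1283.

Ruymgaart, F. H., Shorack, G. R. and van Zwet, W. R. (1972). Asymptotic normality of nonparametric tests for independence. {\em Ann. Math. Statist.} 43, 1122--1135.

Segers, J., van den Akker, R. and Werker, B. J. M. (2014). Semiparametric Gaussian copula models: geometry and efficient rank-based estimation. {\em Ann. Statist.} 42, 1911--1940.

Sz\'ekely, G. J., Rizzo, M. L. and Bakirov, N. K. (2007). Measuring and testing dependence by correlation of distances. {\em Ann. Statist.} 35, 2769--2794.

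van der Vaart, A. W. (1998). {\em Asymptotic Statistics}. Cambridge University Press.

van der Vaart, A. W. and Wellner, J. A. (1996). {\em Weak Convergence and Empirical Processes}. Springer.

\endgroup
\end{document}
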